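\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Qlbar}{\overline{\Q}_l}
\newcommand{\Flbar}{\overline{\F}_l}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
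\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Potential automorphy and missing weights.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field which is not totally real. We show that the gaps between the Hodge--Tate numbers of an irreducible weakly compatible system of $l$-adic representations of $G_F$, of any rank $n\geq 2$, satisfy one of finitely many explicit linear relations. We assume neither self-duality nor purity, and $F$ need not be CM. We also show that an even two-dimensional mod $l$ representation of $G_\Q$ with large image has, up to twist, only finitely many de Rham lifts with equal Hodge--Tate numbers which are unramified outside a given finite set. No bound is placed on the conductor or on the field of coefficients.
\end{abstract}

\maketitle

\section*{Introduction.}

Let $F$ be a number field and let $\Sigma_F$ be the set of its embeddings into $\Qbar$. Let $\CR=\{r_\lambda\}$ be a weakly compatible system of $n$-dimensional $l$-adic representations of $G_F$, in the sense of Barnet-Lamb, Gee, Geraghty and Taylor \cite[\S 5.1]{BLGGT}. Thus the $r_\lambda$ are semi-simple, they are de Rham and almost always crystalline, and they share their characteristic polynomials of Frobenius and their Hodge--Tate numbers
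\[ H_\sigma=\{h_{\sigma,1}\leq \dots\leq h_{\sigma,n}\} \qquad (\sigma\in\Sigma_F). \]
One calls $\CR$ \emph{irreducible} if $r_\lambda$ is irreducible for all $\lambda$ above a set of rational primes of Dirichlet density $1$. We call the $[F:\Q](n-1)$ integers
\[ g_{\sigma,i}=h_{\sigma,i+1}-h_{\sigma,i} \]
the \emph{gaps} of $\CR$. They are unchanged by twisting. We say that the gaps are \emph{generic} if they satisfy no non-trivial relation
\[ \sum_{\sigma,i} a_{\sigma,i}\,g_{\sigma,i}=0 \qquad\text{with } a_{\sigma,i}\in\Z \text{ and } |a_{\sigma,i}|\leq 2(n-1). \]

The conjectures of Fontaine and Mazur \cite{FM} and of Langlands predict that an irreducible $\CR$ is motivic and automorphic. Its Hodge--Tate numbers should therefore be symmetric: there should be an integer $w$ with $H_{c\sigma}=w-H_\sigma$ for every $\sigma$ and every complex conjugation $c\in G_\Q$. (See \cite[Conjecture 3.2.5]{Pat}.) If $F$ has a complex place, the conjectures thus say that most weights do not occur at all. Our first theorem confirms this (see section \ref{sec:systems}).

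\begin{ithm}\label{thmA}
Let $F$ be a number field which is not totally real and let $n\geq 2$. No irreducible weakly compatible system of $n$-dimensional $l$-adic representations of $G_F$ has generic gaps.
\end{ithm}

In particular, among the possible systems of gaps of size at most $X$, the proportion which occur is $O(1/X)$. There is a companion statement for a single representation (see section \ref{sec:single}). Write $\widetilde F$ for the Galois closure of $F$ over $\Q$.

\begin{ithm}\label{thmB}
Let $F$ be a number field of degree $d$ which is not totally real and let $n\geq 2$. Let $l\geq 2\max(d^2n^2,3^d)+2$ be a prime unramified in $F$. Suppose that $r:G_F\to\GL_n(\Qlbar)$ is continuous and has the following properties.
\begin{enumerate}
\item {\bf (Finite ramification)} $r$ is ramified at only finitely many primes.
\item {\bf (Potential diagonalizability)} $r|_{G_{F_v}}$ is potentially diagonalizable for each $v|l$.
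\item {\bf (Large image)} The $d$ conjugates of $\bar r$ define a map $G_{\widetilde F}\to\GL_n(\Flbar)^d$ whose image contains $\SL_n(\F_l)^d$.
\end{enumerate}
Then the gaps of $r$ are not generic.
\end{ithm}

Our last theorem concerns the opposite extreme, in which the gaps vanish. The Fontaine--Mazur conjecture for $\GL_2$ over $\Q$ is open for even representations with equal Hodge--Tate numbers. It predicts that these have finite image up to twist, and so that there are no representations $r$ at all as in the next theorem. We show that there are at most finitely many exceptions (see section \ref{sec:even}).

\begin{ithm}\label{thmC}
Let $l\geq 11$ be a prime and let $S$ be a finite set of primes containing $l$. Let $\rhobar:G_\Q\to\GL_2(\Flbar)$ be a continuous representation with $\det\rhobar(c)=1$ whose image contains $\SL_2(\F_l)$. Up to isomorphism and twisting, there are only finitely many continuous representations $r:G_\Q\to\GL_2(\Qlbar)$ with reduction $\rhobar$ which are unramified outside $S$ and de Rham at $l$ with equal Hodge--Tate numbers.
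\end{ithm}

The idea of using potential automorphy to show that a Galois representation does not exist is due to Calegari. In \cite{Cal1} he proved that an ordinary two-dimensional representation over an imaginary quadratic field, with large residual image, has parallel weight. He did so by applying potential automorphy to its tensor induction. The contradiction there comes from the exterior square lifting for $\GL_4$, which ties the argument to that one case. Theorems \ref{thmA} and \ref{thmB} carry his idea to all dimensions and to all fields with a complex place. When $F$ is CM and $r$ is ordinary with large residual image, the full symmetry follows from Qian's potential automorphy theorem \cite{Qian} and Clozel's purity lemma. It is not known, however, that a compatible system has any ordinary members. For related work on the scarcity of automorphic points in deformation spaces see \cite{CM} and \cite{Chi}.

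Even representations with \emph{distinct} Hodge--Tate numbers are ruled out, under mild hypotheses, in \cite{Cal1} and \cite{Cal2}. If the conductor at $l$ is bounded then Theorem \ref{thmC} follows from a theorem of Allen and Calegari \cite{AC}, which we use. What is new is that the conductor may grow, as may the field of coefficients. The passage to a family of locally abelian representations is modelled on the work of Ghate and Vatsal \cite{GV}; see also \cite{CS}.

We should say plainly that these theorems fall short of what we were aiming for, and that they are more modest than the results of \cite{BLGGT} on which they rest. One would like the full symmetry of Hodge--Tate numbers over every number field, and the full conjecture for even representations. We prove neither. Apart from Corollary \ref{cor:quad}, we do not determine which of the non-generic weights occur, and we cannot exclude the finitely many exceptions in Theorem \ref{thmC}.

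The proofs go as follows. From a representation $r$ of $G_F$ we build an orthogonal representation $s$ of $G_\Q$ such that $\so(s)$ contains $\Ind_{G_F}^{G_\Q}\ad^0 r$. If the gaps of $r$ are generic then $s$ has distinct Hodge--Tate numbers, and so it is potentially automorphic by \cite{BLGGT}. We have no functoriality with which to pass from $s$ back to $r$. In its place we use the vanishing of the adjoint Selmer group of $s$, due to Newton and Thorne \cite{NT} and to Thorne \cite{Tho}. This forces the numerical coincidence behind the Taylor--Wiles method to hold for every direct summand of the adjoint representation separately. For the summand $\Ind\ad^0 r$ it fails as soon as $F$ has a complex place.

Section \ref{sec:reps} contains the constructions, section \ref{sec:selmer} the argument with Selmer groups, and section \ref{sec:main} the proofs of the three theorems.

\subsection*{Notation}
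We follow the conventions of \cite{BLGGT}, to which we refer for the notions of potential diagonalizability (\S 1.4) and of polarized representations (\S 2.1). In particular the cyclotomic character has Hodge--Tate number $-1$, and $\bar r$ is the semi-simplified reduction of $r$. A de Rham representation is \emph{regular} if for each embedding of the base field its Hodge--Tate numbers are distinct. A representation is \emph{strongly irreducible} if its restriction to every open subgroup is irreducible. We write $\End^0$ for endomorphisms of trace zero.

We fix a complex conjugation $c\in G_\Q$ and an embedding $j:\Qbar\hookrightarrow\Qlbar$. If $L\subset\Qbar$ is a number field and $W$ is a de Rham representation of $G_L$ over $\Qlbar$, we write $\HT(W)$ for the multiset $\HT_{j|_L}(W)$. It does not change when $L$ is replaced by a finite extension. It is the multiset of degrees of the Hodge--Tate grading on $W\otimes_{\Qlbar}\C_l$. This grading is functorial and is compatible with duals and tensor products.

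\section{Galois representations.}\label{sec:reps}

\subsection{The defect.}

Let $r$ be a continuous representation of $G_F$ on a $\Qlbar$-vector space $V$ of dimension $n$. Then
\[ \Ind_{G_F}^{G_\Q}V=\bigoplus_{\sigma\in\Sigma_F}V_\sigma, \]
where $gV_\sigma=V_{g\sigma}$ for $g\in G_\Q$, and where $V_\sigma$ is the representation of $G_{\sigma F}$ obtained from $V$ by transport of structure. If $r$ is de Rham then $\HT(V_\sigma)=\HT_{j\sigma}(r)$. We denote this multiset by $H_\sigma$ and define the gaps of $r$ as in the introduction. Set
\[ A(r)=\bigoplus_{\sigma\in\Sigma_F}\End^0(V_\sigma)=\Ind_{G_F}^{G_\Q}\ad^0 r. \]

If $W$ is a de Rham representation of $G_\Q$ we define its \emph{defect} to be
\[ \delta(W)=\dim W^{c=1}-\#\{h\in\HT(W):h<0\}, \]
where elements of $\HT(W)$ are counted with multiplicity. The defect is additive in direct sums.

\begin{lem}\label{lem:defect}
Suppose that $r$ is de Rham and regular and that $n\geq 2$. If $F$ is not totally real then $\delta(A(r))>0$.
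\end{lem}

\begin{proof}
Each $\End^0(V_\sigma)$ has $n(n-1)/2$ negative Hodge--Tate numbers. An orbit of $c$ on $\Sigma_F$ of size $2$ therefore contributes $(n^2-1)-n(n-1)=n-1$ to the defect. If $c\sigma=\sigma$ and $c$ has trace $t$ on $V_\sigma$, then $\End^0(V_\sigma)^{c=1}$ has dimension $(n^2+t^2)/2-1$, and $\sigma$ contributes $(n+t^2)/2-1\geq 0$. As $F$ is not totally real there is an orbit of size $2$.
\end{proof}

\subsection{Strong irreducibility.}

The first part of the next lemma is standard.

\begin{lem}\label{lem:strong}
\begin{enumerate}
\item If $r$ is an irreducible regular de Rham representation of $G_F$, then $r\cong\Ind_{G_{F'}}^{G_F}\rho$ for some finite extension $F'/F$ and some strongly irreducible regular de Rham representation $\rho$ of $G_{F'}$.
\item Let $L\subset\Qbar$ be a number field and let $U$ and $U'$ be strongly irreducible de Rham representations of $G_L$. If $\HT(U\otimes U')$ has no repeated element then $U\otimes U'$ is strongly irreducible.
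\end{enumerate}
\end{lem}

\begin{proof}
For the first part choose an open normal subgroup $H\subset G_F$ for which the semi-simple representation $r|_H$ has as many constituents as possible. These constituents are strongly irreducible. They have different Hodge--Tate numbers, so they are pairwise non-isomorphic. Hence $G_F$ permutes them, and it does so transitively. We take $G_{F'}$ to be the stabilizer of one of them.

For the second part let $H\subset G_L$ be open. The representation $U\otimes U'$ of $H$ is semi-simple, and
\[ \dim\End_H(U\otimes U')=1+\dim\Hom_H(\End^0U,\End^0U'). \]
So if it is reducible there is a non-zero $H$-subrepresentation $W\subset\End^0U$ which also embeds in $\End^0U'$. Suppose that $\HT(W)$ contains some $k\neq 0$. Then $k=h_1-h_2=h_1'-h_2'$ with $h_i\in\HT(U)$ and $h_i'\in\HT(U')$, and $h_1+h_2'=h_2+h_1'$ is a repeated element of $\HT(U\otimes U')$. This is excluded, so $W\otimes\C_l$ lies in the degree zero part of $\End(U\otimes\C_l)$.

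Since $\HT(U)$ has no repeated element, this degree zero part is an algebra of diagonal matrices. Therefore $W$ generates a commutative reduced subalgebra of $\End U$, which is stable under $H$ and strictly larger than $\Qlbar$. An open subgroup of $H$ fixes each of its finitely many idempotents. This contradicts the strong irreducibility of $U$.
\end{proof}

\subsection{Two orthogonal representations.}

By a \emph{symmetric orbit} we mean a $G_\Q$-orbit $\Omega$ of ordered pairs of distinct elements of $\Sigma_F$ which is stable under $(\sigma,\tau)\mapsto(\tau,\sigma)$. If $c\sigma\neq\sigma$ then the orbit of $(\sigma,c\sigma)$ is symmetric. Given such an $\Omega$ we set
\[ P_\Omega(r)=\bigoplus_{(\sigma,\tau)\in\Omega}\Hom(V_\tau,V_\sigma)\ \subset\ \End\Big(\bigoplus_{\sigma}V_\sigma\Big). \]
This is a representation of $G_\Q$. Its Hodge--Tate numbers are the differences $h_{\sigma,i}-h_{\tau,k}$ for $(\sigma,\tau)\in\Omega$ and $1\leq i,k\leq n$. If $n=2$ we also consider the tensor induction
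\[ T(r)=\bigotimes_{\sigma\in\Sigma_F}\End^0(V_\sigma). \]
Its Hodge--Tate numbers are the sums $\sum_\sigma e_\sigma g_{\sigma,1}$ with $e_\sigma\in\{-1,0,1\}$.

\begin{lem}\label{lem:orth}
Let $s$ be either $P_\Omega(r)$ or, when $n=2$, $T(r)$.
\begin{enumerate}
\item $s$ preserves a non-degenerate symmetric bilinear form, and there is a $G_\Q$-equivariant injection $A(r)\hookrightarrow\so(s)$.
\item If $r$ is de Rham and strongly irreducible and $s$ is regular, then $s$ is irreducible.
\item If $r$ is potentially diagonalizable at all primes above $l$, then $s$ is potentially diagonalizable at $l$.
\item If $r$ runs through a weakly compatible system $\CR$, then $s$ runs through a weakly compatible system for $G_\Q$, which we denote by $P_\Omega(\CR)$ or $T(\CR)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On $P_\Omega(r)$ we use the form $(f,f')\mapsto\tr(ff')$. It pairs $\Hom(V_\tau,V_\sigma)$ perfectly with $\Hom(V_\sigma,V_\tau)$, so it is non-degenerate because $\Omega$ is symmetric. An element $X=(X_\sigma)$ of $A(r)$ acts by $f\mapsto Xf-fX$. This action is $G_\Q$-equivariant and lies in $\so(s)$. If $X$ kills $\Hom(V_\tau,V_\sigma)$ then $X_\sigma$ is a scalar and hence zero. Every $\sigma$ is the first entry of some element of $\Omega$, so the action is faithful. On $T(r)$ we use the tensor product of the trace forms, and we let $X_\sigma$ act by the commutator on the factor indexed by $\sigma$. The kernel is an ideal of $\bigoplus_\sigma\mathfrak{sl}_2$ containing none of the simple factors, so it is zero.

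(2) By Lemma \ref{lem:strong}(2) each summand $\Hom(V_\tau,V_\sigma)$ of $P_\Omega(r)$ is irreducible under $G_{\widetilde F}$. The summands have different Hodge--Tate numbers and are permuted transitively by $G_\Q$, so $P_\Omega(r)$ is irreducible. If $n=2$ then the Zariski closure of the image under $r$ of any open subgroup contains $\SL_2$. Hence each $\End^0(V_\sigma)$ is strongly irreducible, and we apply Lemma \ref{lem:strong}(2) repeatedly.

(3) Potential diagonalizability may be tested after a finite extension of $\Q_l$. It is preserved by restriction, duals, direct sums and tensor products, by the list of properties of the relation `connects' in \cite[\S 1.4]{BLGGT}.

(4) After restriction to $G_{\widetilde F}$ the representation $s$ is built from the $V_\sigma$ by linear algebra. So it is semi-simple and de Rham, it is crystalline for almost all $l$, and its Hodge--Tate numbers are given by the formulae above. It is unramified outside $l$ and a fixed finite set. The trace of $g\in G_\Q$ on $P_\Omega(r)$ is the sum of $\tr(g|V_\sigma)\tr(g^{-1}|V_\tau)$ over the $(\sigma,\tau)\in\Omega$ fixed by $g$. Its trace on $T(r)$ is the product of $\tr(g^m|\End^0V_\sigma)$ over the orbits of $g$ on $\Sigma_F$, where $m$ is the size of the orbit and $\sigma$ is any element of it. If $g$ is a power of $\Frob_p$, with $p\neq l$ outside the fixed finite set, these traces lie in the coefficient field of $\CR$ and do not depend on $\lambda$. The same is then true of the characteristic polynomial of $\Frob_p$.
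\end{proof}

\begin{lem}\label{lem:generic}
Suppose that $r$ is de Rham with generic gaps. Then $r$ is regular. If $n=2$ then $T(r)$ is regular. If $n\geq 3$ and $\Omega$ is a symmetric orbit, then there is an integer $b$, depending only on $\Omega$ and the $H_\sigma$, such that $P_\Omega(r\otimes(\det r)^b)$ is regular.
\end{lem}

\begin{proof}
The first two assertions are immediate from the definitions. Suppose that $n\geq 3$. Let $m_\sigma$ be the mean of $H_\sigma$ and put $x_{\sigma,i}=h_{\sigma,i}-m_\sigma$. Then
\[ n\,x_{\sigma,i}=\sum_{a<i}a\,g_{\sigma,a}-\sum_{a\geq i}(n-a)\,g_{\sigma,a}. \]
Regard these as linear forms in the gaps. For fixed $\sigma$ the only relation between them is $\sum_ix_{\sigma,i}=0$. As $n\geq 3$, the $2n$ forms $\pm x_{\sigma,i}$ are distinct and non-zero. It follows that the forms $x_{\sigma,i}-x_{\tau,k}$ with $\sigma\neq\tau$ are pairwise distinct. The difference of two of them, multiplied by $n$, has integer coefficients of absolute value at most $2(n-1)$. So they take distinct values at our generic gaps.

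The Hodge--Tate numbers of $P_\Omega(r\otimes(\det r)^b)$ are
\[ x_{\sigma,i}-x_{\tau,k}+(1+nb)(m_\sigma-m_\tau). \]
By what we have just seen, any two of these agree for at most one value of $b$.
\end{proof}

\section{Selmer groups.}\label{sec:selmer}

\subsection{Three known results.}

We fix an isomorphism $\imath:\Qlbar\to\C$. The first result is a special case of \cite[Theorem 4.5.1]{BLGGT}.

\begin{thm}\label{thm:pot}
Let $K$ be an imaginary CM field and let $K^{\mathrm{av}}/K$ be a finite Galois extension. Let $l\geq 2(N+1)$ be a prime with $\zeta_l\notin K$. Let $(s,\mu)$ be an $N$-dimensional, totally odd, regular algebraic, polarized $l$-adic representation of $G_K$. Suppose that $s$ is potentially diagonalizable at all primes above $l$ and that $\bar s|_{G_{K(\zeta_l)}}$ is irreducible. Then there are a finite CM extension $K'/K$, linearly disjoint from $K^{\mathrm{av}}$ over $K$, and a regular algebraic, cuspidal, polarizable automorphic representation $\pi$ of $\GL_N(\A_{K'})$, such that $r_{l,\imath}(\pi)\cong s|_{G_{K'}}$.
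\end{thm}

If $s$ is an irreducible polarized representation of $G_{K'}$, where $K'$ is an imaginary CM field, then $\ad s$ denotes the representation of $G_{(K')^+}$ on $\End(s)$ in which $G_{K'}$ acts by conjugation and $c$ acts by $X\mapsto -X^*$. Here $X^*$ is the adjoint of $X$ with respect to the polarization. The second result is the main theorem of \cite{Tho}.

\begin{thm}\label{thm:thorne}
Let $K'$ be an imaginary CM field and let $\pi$ be a regular algebraic, cuspidal, polarizable automorphic representation of $\GL_N(\A_{K'})$. If the restriction of $r_{l,\imath}(\pi)$ to $G_{K'(\zeta_{l^\infty})}$ is irreducible, then $H^1_f((K')^+,\ad r_{l,\imath}(\pi))=0$.
\end{thm}

The third is the Poitou--Tate formula for Bloch--Kato Selmer groups (see \cite[II.2.2]{FPR}).

\begin{prop}\label{prop:PT}
Let $E$ be a number field and let $W$ be a finitely ramified de Rham representation of $G_E$ over $\Qlbar$. Then
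\begin{multline*}
\dim H^1_f(E,W)-\dim H^1_f(E,W^\vee(1))=\dim W^{G_E}-\dim W^\vee(1)^{G_E}\\
+\sum_{\tau:E\hookrightarrow\Qlbar}\#\{h\in\HT_\tau(W):h<0\}-\sum_{v|\infty}\dim W^{G_{E_v}}.
\end{multline*}
\end{prop}

\subsection{Vanishing of the defect.}

All three of our theorems rest on the next proposition.

\begin{prop}\label{prop:key}
Let $l\geq 2(N+1)$ be a prime and let $s:G_\Q\to\mathrm{O}_N(\Qlbar)$ be a continuous, finitely ramified representation. Suppose that $s$ is potentially diagonalizable at $l$ and regular, and that $\bar s|_{G_{\Q(\zeta_l)}}$ is irreducible. Then $\delta(W)=0$ for every subrepresentation $W$ of $\so(s)$.
\end{prop}

\begin{proof}
Let $L$ be the extension of $\Q(\zeta_l)$ cut out by $\bar s$. Choose an imaginary quadratic field $K\not\subset L$ and let $\eta$ be its quadratic character. Write $(\ ,\ )$ for the symmetric form preserved by $s$. The form $\langle x,y\rangle=(x,s(c)y)$ is also symmetric, and it makes $(s|_{G_K},\eta)$ a totally odd polarized representation. We apply Theorem \ref{thm:pot} with $K^{\mathrm{av}}=KL$. This gives a CM field $K'\supset K$ over which $s$ is automorphic, and such that $s|_{G_{K'(\zeta_l)}}$ is irreducible. Put $E=(K')^+$, so that $K'=EK$.

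We check that $s$ remains irreducible on $H=G_{K'(\zeta_{l^\infty})}$. The group $G_{K'(\zeta_l)}/H\cong\Z_l$ permutes the isotypic components of $s|_H$ transitively. As $N<l$ there is only one, so $\End_H(s)$ is a matrix algebra, of dimension $m^2$ say. A topological generator of $\Z_l$ acts on it by an inner automorphism, whose fixed subalgebra has dimension at least $m$. This fixed subalgebra is $\End_{G_{K'(\zeta_l)}}(s)=\Qlbar$, so $m=1$.

Let $\mathfrak a$ denote $\End(s)$ with the action of $G_\Q$ under which $g\in G_K$ acts by $X\mapsto s(g)Xs(g)^{-1}$ and $g\notin G_K$ acts by $X\mapsto -s(g)\,{}^t\!X\,s(g)^{-1}$. Then
\[ \mathfrak a\cong\so(s)\oplus(\mathrm{Sym}^2 s\otimes\eta), \]
and this representation is semi-simple. Since $X^*=s(c)\,{}^t\!X\,s(c)$, the restriction of $\mathfrak a$ to $G_E$ is $\ad(s|_{G_{K'}})$. So Theorem \ref{thm:thorne} gives $H^1_f(E,\mathfrak a)=0$. Moreover $\mathfrak a^\vee(1)^{G_E}=0$, because $s$ and $s(1)$ are irreducible on $G_{K'}$ and have different Hodge--Tate numbers.

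Now let $W$ be any $G_\Q$-subrepresentation of $\mathfrak a$. It is a direct summand, so $H^1_f(E,W)=0$ and $W^\vee(1)^{G_E}=0$. Because $W$ is a representation of $G_\Q$ and $E$ is totally real, the second line of the formula in Proposition \ref{prop:PT} equals $-[E:\Q]\,\delta(W)$. That formula therefore reads
\[ [E:\Q]\,\delta(W)=\dim H^1_f(E,W^\vee(1))+\dim W^{G_E}, \]
and so $\delta(W)\geq 0$.

On the other hand $\delta(\mathfrak a)=0$. Indeed $\mathfrak a^{c=1}$ is the orthogonal Lie algebra of $\langle\ ,\ \rangle$, which has dimension $N(N-1)/2$. Since $s$ is regular, this is also the number of negative Hodge--Tate numbers of $\mathfrak a$. Applying the inequality both to $W$ and to a complement of $W$ in $\mathfrak a$, we obtain $\delta(W)=0$.
\end{proof}

\section{The main theorems.}\label{sec:main}

\subsection{A single representation.}\label{sec:single}

\begin{thm}\label{thm:single}
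Let $F$ be a number field which is not totally real and let $n\geq 2$. Let $r:G_F\to\GL_n(\Qlbar)$ be continuous, finitely ramified, and potentially diagonalizable at all primes above $l$. Let $s$ be $P_\Omega(r)$ for some symmetric orbit $\Omega$ or, when $n=2$, $T(r)$. If $l\geq 2(\dim s+1)$ and $\bar s|_{G_{\Q(\zeta_l)}}$ is irreducible, then $s$ is not regular.
\end{thm}

\begin{proof}
If $s$ is regular then so is $r$. Lemma \ref{lem:orth} and Proposition \ref{prop:key} then give $\delta(A(r))=0$, contradicting Lemma \ref{lem:defect}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that the gaps are generic. If $n=2$ put $s=T(r)$. If $n\geq 3$ choose a symmetric orbit $\Omega$, replace $r$ by the twist provided by Lemma \ref{lem:generic}, and put $s=P_\Omega(r)$. In both cases $s$ is regular and $\dim s\leq\max(d^2n^2,3^d)$.

As $\SL_n(\F_l)^d$ is perfect, the third hypothesis is preserved by twisting and by restriction to $G_{\widetilde F(\zeta_l)}$. This group acts irreducibly on the reduction of $T(r)$. If $n\geq 3$ it acts on the reductions of the summands $\Hom(V_\tau,V_\sigma)$ by irreducible and pairwise non-isomorphic representations. These summands are permuted transitively by $G_{\Q(\zeta_l)}$, because $\widetilde F\cap\Q(\zeta_l)=\Q$. So in both cases $\bar s|_{G_{\Q(\zeta_l)}}$ is irreducible, and we have contradicted Theorem \ref{thm:single}.
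\end{proof}

\subsection{Compatible systems.}\label{sec:systems}

We will use two further facts from \cite{BLGGT}. By Proposition 5.3.2 there, if $\{s_\lambda\}$ is a regular weakly compatible system for $G_\Q$, then for all $\lambda$ above a set of primes $l$ of density $1$, every irreducible subrepresentation $s$ of $s_\lambda$ has $\bar s|_{G_{\Q(\zeta_l)}}$ irreducible. By Lemma 1.4.3 there, a crystalline representation of $G_{\Q_l}$ whose Hodge--Tate numbers lie in an interval $[a,a+l-2]$ is potentially diagonalizable.

\begin{thm}\label{thm:system}
Let $F$ be a number field, let $\sigma_0\in\Sigma_F$ satisfy $c\sigma_0\neq\sigma_0$, and let $\Omega$ be the orbit of $(\sigma_0,c\sigma_0)$. Let $\CR=\{r_\lambda\}$ be an irreducible weakly compatible system for $G_F$ of rank $n\geq 2$. Suppose either that $P_\Omega(\CR)$ is regular, or that $n=2$ and $T(\CR)$ is regular. Then $r_\lambda$ is induced from a character for all $\lambda$ above a set of primes of density $1$, and there is an integer $w$ such that $H_{c\sigma}=w-H_\sigma$ for all $\sigma$.
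\end{thm}

\begin{proof}
Let $\{s_\lambda\}$ be the system which is assumed to be regular. Its regularity implies that of $\CR$. For all $\lambda$ above a set of primes $l$ of density $1$ the following hold:
\begin{itemize}
\item $r_\lambda$ is irreducible and $l\geq 2(\dim s_\lambda+1)$;
\item every irreducible subrepresentation $s$ of $s_\lambda$ is potentially diagonalizable at $l$ and has $\bar s|_{G_{\Q(\zeta_l)}}$ irreducible.
\end{itemize}
Fix such a $\lambda$, and take $j$ to induce $\lambda$ on the coefficient field. By Lemma \ref{lem:strong}(1) we may write $r_\lambda=\Ind_{G_{F'}}^{G_F}\rho$ with $\rho$ strongly irreducible and regular. Note that $F'$ is not totally real. Suppose that $\dim\rho\geq 2$.

In the case of $T(\CR)$ we then have $F'=F$, and we put $s=T(\rho)$. In the case of $P_\Omega(\CR)$ choose $\sigma_0'\in\Sigma_{F'}$ extending $\sigma_0$, let $\Omega'$ be the orbit of $(\sigma_0',c\sigma_0')$, and put $s=P_{\Omega'}(\rho)$. Each $V_\sigma$ is the direct sum of the spaces $V_{\sigma'}$ attached to $\rho$, for $\sigma'$ extending $\sigma$, and $\Omega'$ maps into $\Omega$. So in both cases $s$ is a subrepresentation of $s_\lambda$, and in particular it is regular. It is irreducible by Lemma \ref{lem:orth}(2). Thus Proposition \ref{prop:key} applies to $s$, and with Lemma \ref{lem:orth}(1) it gives $\delta(A(\rho))=0$. This contradicts Lemma \ref{lem:defect}.

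Hence $\rho$ is a de Rham character of $G_{F'}$. Let $h_{\sigma'}$ be its Hodge--Tate number at $\sigma'\in\Sigma_{F'}$. By the theory of algebraic Hecke characters (see \cite[\S A.2]{BLGGT}) the integer $w=h_{\sigma'}+h_{c\sigma'}$ does not depend on $\sigma'$. As $H_\sigma$ consists of the $h_{\sigma'}$ with $\sigma'$ extending $\sigma$, we get $H_{c\sigma}=w-H_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Suppose that $\CR$ has generic gaps, and choose $\sigma_0$ with $c\sigma_0\neq\sigma_0$. Twisting $\CR$ by a power of its determinant affects neither its gaps nor its irreducibility. So by Lemma \ref{lem:generic} we may assume that Theorem \ref{thm:system} applies. Its conclusion gives the relation $g_{\sigma_0,1}=g_{c\sigma_0,n-1}$, so the gaps are not generic after all.
\end{proof}

In one case the answer is complete. This is the analogue for compatible systems of Calegari's theorem, with no hypothesis of ordinarity or of large image.

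\begin{cor}\label{cor:quad}
Let $F$ be an imaginary quadratic field. The two gaps of an irreducible regular weakly compatible system for $G_F$ of rank $2$ are equal.
\end{cor}

\begin{proof}
Suppose that the gaps $g,g'>0$ are different. The Hodge--Tate numbers of $P_\Omega(\CR)$ are the eight numbers $\pm m\pm g/2\pm g'/2$, where $m$ is the difference between the means of the two sets $H_\sigma$. Twisting $\CR$ by an algebraic Hecke character of $F$, we can make $m$ as large as we like. Then $P_\Omega(\CR)$ is regular, and Theorem \ref{thm:system} gives $g=g'$.
\end{proof}

\subsection{Even representations.}\label{sec:even}

We keep the notation and hypotheses of Theorem \ref{thmC}. We may assume that $\rhobar$ is unramified outside $S$. Let $\CO\subset\Qlbar$ be the ring of integers of a finite extension of $\Q_l$, with uniformizer $\varpi$, over whose residue field $\rhobar$ is defined. Let $\psi$ be the Teichm\"uller lift of $\det\rhobar$. Let $R$ be the universal ring over $\CO$ for deformations of $\rhobar$ which are unramified outside $S$ and have determinant $\psi$. By a \emph{point} of a quotient of $R$ we mean a continuous $\CO$-algebra map $x$ from it to $\Qlbar$, and we write $r_x$ for the resulting representation.

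We need the following special case of \cite[Theorem 1]{AC}.

\begin{thm}\label{thm:AC}
Let $E$ be a totally real field and let $l>7$. Let $\rhobar_E$ be a two-dimensional representation of $G_E$ over $\CO/\varpi$, unramified at the primes above $l$, such that $\ad^0\rhobar_E|_{G_{E(\zeta_l)}}$ is absolutely irreducible. Then the universal ring for deformations of $\rhobar_E$ which are unramified above $l$ and outside a given finite set is finite over $\CO$.
\end{thm}

Let $K_0/\Q_l$ be the extension cut out by $\rhobar|_{G_{\Q_l}}$. For a finite Galois extension $K'/\Q_l$ containing $K_0$, let $R^{K'}$ be the largest quotient of $R$ over which the inertia group $I_{K'}$ acts trivially.

\begin{lem}\label{lem:finite}
The ring $R^{K'}$ is finite over $\CO$.
\end{lem}

\begin{proof}
By \cite[Lemma A.2.1]{BLGGT} there is a totally real Galois extension $E/\Q$ whose completions above $l$ are all isomorphic to $K'$, and which is linearly disjoint from the extension of $\Q(\zeta_l)$ cut out by $\rhobar$. As $\SL_2(\F_l)$ is perfect it lies in $\rhobar(G_{E(\zeta_l)})$, so Theorem \ref{thm:AC} applies to $\rhobar|_{G_E}$. Let $R_E$ be the universal ring for deformations of $\rhobar|_{G_E}$ unramified outside $S$. Restriction makes $R$ a finite $R_E$-algebra, by the argument of \cite[Lemma 1.2.3(1)]{BLGGT}. The map $R_E\to R^{K'}$ factors through the ring of Theorem \ref{thm:AC}, and the lemma follows.
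\end{proof}

Now let $K\subset\Qlbar$ be $\Q_l$ or one of its three quadratic extensions, and let $U\subset\CO_K^\times$ be the group of principal units. If $K=\Q_l$ put $U^+=\{1\}$ and $U^-=U$. Otherwise let $U^\pm$ be the subgroup on which the non-trivial element of $\Gal(K/\Q_l)$ acts by $\pm 1$. In both cases $U=U^+\times U^-$, and the logarithm shows that $U^-\cong\Z_l$. Fix a topological generator $u$ of $U^-$. We view $\CO_K^\times$ inside $G_K^{\mathrm{ab}}$ by local class field theory. Let $B_K$ be the largest quotient of $R$ over which $G_K$ acts through $G_K^{\mathrm{ab}}/U^+$.

\begin{prop}\label{prop:abelian}
The ring $B_K$ has only finitely many points.
\end{prop}

\begin{proof}
We may assume that $B_K\neq 0$. Let $\gamma\in\GL_2(B_K)$ be the image of $u$. As $U^-$ is pro-$l$, the matrix $\gamma$ has determinant $1$ and unipotent reduction. So there is a local homomorphism
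\[ \Lambda=\CO[[X]]\longrightarrow B_K,\qquad X\longmapsto\tr\gamma-2. \]
Over $B_K/(\varpi,X)$ the Cayley--Hamilton theorem gives $(\gamma-1)^2=0$, and hence $\gamma^l=1$. So over this ring $I_K$ acts through a finite quotient of $\CO_K^\times$, and $B_K/(\varpi,X)$ is a quotient of some $R^{K'}/\varpi$. By Lemma \ref{lem:finite} it is finite. By Nakayama's lemma $B_K$ is finite over $\Lambda$.

Suppose that $\Lambda\to B_K$ is injective. By the lying-over theorem the point $X\mapsto u+u^{-1}-2$ of $\Lambda$ extends to a point $y$ of $B_K$. The matrix $y(\gamma)$ has the distinct eigenvalues $u$ and $u^{-1}$, and $r_y(G_K)$ is abelian. Hence $r_y|_{G_K}=\chi\oplus\psi\chi^{-1}$ for a character $\chi$ with $\chi(u)=u$ and $\chi(U^+)=1$. On $U$ the character $\chi^2$ is $z\mapsto z^2$ if $K=\Q_l$, and it is $z\mapsto z/\bar z$ otherwise, where $\bar z$ is the conjugate of $z$ over $\Q_l$. In either case $\chi^2$ is potentially crystalline with non-zero Hodge--Tate numbers. The orthogonal representation $s=\ad^0r_y$ of $G_\Q$ satisfies
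\[ s|_{G_K}\cong\chi^2\psi^{-1}\oplus 1\oplus\chi^{-2}\psi, \]
so it is potentially diagonalizable and regular. Also $l\geq 8$, and $\bar s|_{G_{\Q(\zeta_l)}}$ is irreducible. As $\so(s)\cong s$, Proposition \ref{prop:key} gives $\delta(s)=0$. However $r_y(c)$ has square $1$ and determinant $1$, so it is a scalar, and $\delta(s)=3-1=2$.

This contradiction shows that some non-zero $f\in\Lambda$ maps to zero in $B_K$. By the Weierstrass preparation theorem $(\Lambda/f)[1/l]$ is finite-dimensional over $\Q_l$. The same is then true of $B_K[1/l]$, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $r$ be as in the theorem. By a theorem of Sen \cite{Sen}, a Tate twist of $r$ has finite image on $I_{\Q_l}$. The character $\psi/\det r$ takes values in a pro-$l$ group, so it has a square root with trivial reduction which is unramified outside $S$. Twisting by this square root, we may assume that $r=r_x$ for a point $x$ of $R$. The group $r_x(I_{\Q_l})$ is then finite, since its projective image and its determinant are finite. It is enough to show that there are only finitely many such $x$.

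The group $P=r_x(I_{K_0})$ is finite and has trivial reduction, so it is an $l$-group. It lies in $\SL_2(\Qlbar)$ and is normal in $r_x(G_{\Q_l})$. If $P$ is trivial then $x$ is a point of $R^{K_0}$, and there are finitely many of these by Lemma \ref{lem:finite}.

Suppose that $P$ is not trivial. As $l$ is odd, $P$ acts through a sum of two characters $\theta\oplus\theta^{-1}$ with $\theta\neq\theta^{-1}$. The group $G_{\Q_l}$ permutes the two eigenlines. Let $G_K$ be the subgroup which preserves both of them, so that $[K:\Q_l]\leq 2$ and $r_x|_{G_K}=\chi\oplus\psi\chi^{-1}$ for some character $\chi$. If $K\neq\Q_l$ then these two characters are conjugate under $\Gal(K/\Q_l)$, so they agree on $U^+$. As $U^+$ is pro-$l$, both are trivial on it. In either case $x$ is a point of $B_K$. There are four possibilities for $K$, so the theorem follows from Proposition \ref{prop:abelian}.
\end{proof}

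\end{document}
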